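\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{exm}[lemma]{Example}
\numberwithin{equation}{section}
\def\ve{\varepsilon}
\def\bt{\mathbf t}
\def\bn{\mathbf n}
\def\TT{\mathbb T}
\def\cS{\mathcal S}

\begin{document}
\title[Dense Exponential Fermi Acceleration]{Exponential Fermi Acceleration is Dense among Smooth Convex Billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every smooth strictly convex planar billiard with a periodically moving boundary can be $C^\infty$-approximated by one in which a set of initial conditions of infinite measure gains energy exponentially. Consequently, given any subexponential function, the mean energy of a Maxwellian ensemble in a generic such billiard exceeds that function at arbitrarily large times.
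\end{abstract}
\maketitle

\section{Introduction}
Fermi \cite{F} suggested in 1949 that cosmic particles owe their high energy to repeated encounters with moving magnetic clouds, and Ulam \cite{U} turned this into a question about a ball and a periodically moving wall. In one dimension a sufficiently smooth wall cannot accelerate the ball, because of KAM curves \cite{P,LL}. The same holds for the breathing circle \cite{KP}.

Other planar tables behave differently. Loskutov, Ryabov and Akinshin \cite{LRA} conjectured that acceleration occurs when the frozen billiards, obtained by stopping the wall, are chaotic. Gelfreich and Turaev \cite{GT} constructed exponentially accelerating orbits from horseshoes of the frozen billiards. In a smooth bounded table no faster growth is possible \cite{GRT12}. Unbounded orbits also exist near ellipses \cite{DFT}. These constructions do not give sets of positive measure, so they say nothing about ensembles. Gelfreich, Rom-Kedar and Turaev \cite{GRT14} conjectured that ensembles accelerate exponentially in a wide class of systems whose frozen phase space is mixed. Batisti\'c \cite{B} supported this for generic billiards by a Markov model and by simulations; see also \cite{PT}. The closest rigorous results concern a rectangle with moving slits, a model going back to \cite{STR}. There Zhou \cite{Z} and Karagulyan and Zhou \cite{KZ} found exponentially accelerating sets of infinite measure. Both proofs depend on the discontinuity created by the end of a slit.

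We study tables without singularities. Let $\mathcal K$ be the space of families $\Gamma_t$ of closed convex plane curves of positive curvature which are $C^\infty$ in all variables and $1$-periodic in $t$. Support functions identify $\mathcal K$ with an open subset of $C^\infty(\TT^2)$, where $\TT=\mathbb R/\mathbb Z$. A particle moves freely inside $\Gamma_t$ and reflects elastically in the frame of the wall. We write $v(t)$ for its velocity. A trajectory is \emph{regular} as long as its collisions are transversal and do not accumulate.

We show that exponential acceleration on a set of infinite measure occurs for a dense subset of $\mathcal K$, and that the mean energy of an ensemble is generically unbounded.

\section{Main Results}

\begin{thm}\label{thm1}
For a dense set of tables in $\mathcal K$ there are $\zeta>0$ and a set of initial positions and velocities, of infinite Lebesgue measure, whose trajectories are regular for all $t\ge0$ and satisfy
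$$\lim_{t\to+\infty}\frac1t\log|v(t)|=\zeta .$$
\end{thm}

Fix a positive probability density on the plane of velocities, for instance a Maxwellian. At $t=0$ take an ensemble with this velocity distribution, spread uniformly over the table. Let $\mathcal E_\Gamma(n)$ be its mean energy at time $n$. Trajectories which are not regular up to time $n$, or which collide at time $n$, are counted with zero energy.

\begin{thm}\label{thm2}
Let $\phi(n)=o(n)$. For a dense $G_\delta$ set of tables in $\mathcal K$ we have $\mathcal E_\Gamma(n)>e^{\phi(n)}$ for infinitely many $n\in\mathbb N$. In particular, the mean energy in a generic table has no polynomial bound.
\end{thm}

\begin{exm}
Static tables belong to $\mathcal K$. Thus in every smooth table of positive curvature, an arbitrarily $C^\infty$-small periodic vibration of the wall can destroy Poincar\'e recurrence on a set of infinite measure. Static tables also show that neither theorem holds for all of $\mathcal K$.
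\end{exm}

The accelerating particles run close to the wall, making about $q\gg1$ collisions per revolution. Let $k$ be the curvature, $s$ the arclength and $|\Gamma_t|$ the perimeter, and put
$$\Lambda(t)=\oint_{\Gamma_t} k^{2/3}\,ds,\qquad \kappa(t)=\frac{\Lambda(t)^3}{12|\Gamma_t|}.$$
For most of the period a particle follows an elliptic periodic orbit of the frozen billiard. Near the maximum of $\kappa$ it passes from an orbit of period $q$ to an invariant curve, and then to an orbit of period $q+1$. Near the minimum it goes back. This gives $\zeta\sim q^{-3}(\max\kappa-\min\kappa)$. The main task is to make the total measure lost in all these transfers finite.

Several ingredients have precedents. The normal form is a time-dependent version of the interpolating Hamiltonian of Marvizi and Melrose \cite{MM}. Transport by resonances in moving billiards was studied in \cite{IN}, and capture into an island followed by release is the mechanism proposed in \cite{GRT14}. Several mirrors are used to realize a given transformation of rays in \cite{PTT}. Each transfer is a slow passage through a pitchfork bifurcation, as in \cite{KG,K}. The last step is a trapping region argument of the kind used in \cite{Z}. We prove all the versions that we need.

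Section \ref{ScPrel} describes the collision map and Section \ref{ScNF} the normal form for one revolution. In Section \ref{ScCons} we construct the perturbation. Section \ref{ScAd} follows a particle through one period. Both theorems are proved in Section \ref{ScTrap}, and Section \ref{ScEnd} lists open problems.

\section{Preliminaries}\label{ScPrel}

\subsection{The Collision Map}
Parametrize $\Gamma_t$ counterclockwise by $\gamma(x,t)$, $x\in\TT$, with Lazutkin's normalization $k^{2/3}|\gamma_x|=\Lambda(t)$. Let $\bt$ be the unit tangent, $\vartheta$ its angle, $\bn$ the inward normal, and $s(x,t)$ the arclength from $x=0$. We record a collision by $(x,t,\eta,\ve)$, where the outgoing velocity is
$$v=\gamma_t+\ve^{-1}(\bt\cos\eta+\bn\sin\eta).$$
\emph{Frozen} means evaluated at $\ve=0$. Until the end of Section \ref{SsAA}, $O(g)$ denotes $g$ times a function which is smooth also across $\eta=0$ and $\ve=0$. The Poincar\'e--Cartan form is
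$$\lambda=v\cdot d\gamma-\tfrac12|v|^2dt=\sigma\,dx-E\,dt,$$
$$\sigma=\gamma_t\cdot\gamma_x+\ve^{-1}|\gamma_x|\cos\eta,\qquad E=\tfrac12(\ve^{-2}-|\gamma_t|^2).$$
Put $k_\ve=k+2\ve\vartheta_t+\ve^2\,\bn\cdot\gamma_{tt}$.

\begin{lemma}\label{LmF}
The collision map $F$ is smooth for small $\eta,\ve$ of either sign, and
$$x'=x+\frac{2\eta}{k_\ve|\gamma_x|}+O(\eta^2),\qquad \eta'=\eta+O(\eta^2),$$
$$t'=t+O(\ve\eta),\qquad \ve'=\ve+O(\ve^2\eta).$$
Moreover $F^*\lambda-\lambda=d\mathfrak a$, where $\mathfrak a=\frac12|v|^2(t'-t)=O(\eta/\ve)$.
\end{lemma}

\begin{proof}
With $t'=t+\ve\ell$, the next collision is determined by
\begin{equation}\label{Coll}
\gamma(x',t+\ve\ell)-\gamma(x,t)-\ve\ell\gamma_t(x,t)=\ell(\bt\cos\eta+\bn\sin\eta).
\end{equation}
The tangential component gives $x'-x=\ell\cos\eta/|\gamma_x|+O(\ell^2)$. We divide the normal component by $\ell$ and use $\bn\cdot\gamma_{xt}=|\gamma_x|\vartheta_t$. The implicit function theorem gives $\ell=2\eta/k_\ve+O(\eta^2)$. The vector $\ve(v-\gamma_t(x',t'))$ has length $1+O(\ve\eta)$. Its component along the new normal is $\eta-k_\ve\ell+O(\eta^2)=-\eta+O(\eta^2)$. This yields $\ve'$ and $\eta'$. The last claim is the first variation formula for the action.
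\end{proof}

\subsection{A Nondegeneracy Condition}
For each $t$ define $b$ on $0\le x\le1$ by
\begin{equation}\label{Defb}
b(0)=0,\qquad b_x=\frac{4\vartheta_t}{3k}+\frac23\int_0^x\frac{\vartheta_{xt}}{k}\,dx .
\end{equation}

\begin{lemma}\label{LmGen}
The following holds for a dense set of tables. The function $\kappa$ has a nondegenerate local maximum $t_1\in(0,1)$ and a nondegenerate local minimum $t_2\in(0,1)$ with $\kappa(t_1)>\kappa(t_2)$. At each of these times the functions
\begin{equation}\label{Indep}
x,\qquad b^ms^p\quad(m+p\le5)
\end{equation}
are linearly independent on $(0,1)$.
\end{lemma}

\begin{proof}
Let $\rho=1/k$, as a function of $\vartheta$. After a small perturbation its second complex Fourier coefficient never vanishes, so no $\Gamma_t$ is a circle. Passing to a parallel curve adds a constant to $\rho$. The derivative of $\log\kappa$ with respect to this constant is
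$$\frac{\oint\rho^{-2/3}d\vartheta}{\oint\rho^{1/3}d\vartheta}-\frac{2\pi}{\oint\rho\,d\vartheta},$$
which is positive by Chebyshev's integral inequality. So we can change $\kappa$ into any nearby function. This gives $t_1$ and $t_2$.

Fix $t=t_i$ and note that $|\gamma_x|=\Lambda^3\vartheta_x^{-2}$. Consider periodic functions $f$ such that
$$V_x=|\gamma_x|(f\bn-2f_x\vartheta_x^{-1}\bt)\qquad\text{and}\qquad f_x\vartheta_x^{-3}$$
have zero mean. Add $z(t-t_i)V(x)$, cut off in time, to $\gamma$. This preserves the normalization and $\kappa$ to first order at $t_i$, and replaces $\vartheta_t$ by $\vartheta_t+zf$. So $b$ becomes $b+zb_f$, where
$$\partial_xb_f=\frac{2f}{k}-\frac{2f(0)}{3k(0)}-\frac23\int_0^xf\,\partial_x(1/k)\,dx .$$
The Gram determinant of \eqref{Indep} is a polynomial in $z$ whose top coefficient is the Gram determinant for $b_f$. It suffices to make the latter nonzero. After integration by parts, this determinant and the three linear constraints on $f$ are continuous in the $C^0$ topology. So we may take $f$ continuous and nowhere differentiable, and smooth it afterwards.

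Then $b_f$ is smooth on no interval. A continuous root of a nonzero polynomial with smooth coefficients is smooth on some interval, since on some interval it is a simple root of a derivative of that polynomial. Hence a relation among \eqref{Indep} cannot involve $b_f$. A nontrivial relation would therefore make $dx/ds=k^{2/3}/\Lambda$ a polynomial in $s$. Being smooth and periodic, it would be constant, and $\Gamma_{t_i}$ would be a circle.
\end{proof}

From now on we fix such a table.

\section{The Normal Form}\label{ScNF}

\subsection{The Action-Angle Coordinates}\label{SsAA}

\begin{lemma}\label{LmJ}
There is a function $J=\dfrac{2\eta^3}{3\ve k_\ve}(1+O(\eta))$ whose Hamiltonian vector field is smooth, and whose time-one map has the form given in Lemma \ref{LmF} and the same Taylor series in $\eta$ as $F$.
\end{lemma}

\begin{proof}
The operator $F^*-1$ raises the order of vanishing in $\eta$, so $\mathcal X=\log F^*$ is a formal vector field. Its Lie derivative satisfies $L_{\mathcal X}\lambda=d\mathfrak b$ with $\mathfrak b=\frac{\log F^*}{F^*-1}\mathfrak a$. Thus $\iota_{\mathcal X}d\lambda=dJ$, where $J=\mathfrak b-\lambda(\mathcal X)=O(\eta/\ve)$. The identity $\partial_\eta J=-\partial_\eta\sigma\cdot\mathcal X(x)$ gives the leading term. Realize the series $\ve J$ by a smooth function. Hamilton's equations
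$$\dot x=-J_\sigma,\quad \dot\sigma=J_x,\quad \dot t=J_E,\quad \dot E=-J_t$$
show that $\dot x,\dot\eta,\dot t/\ve,\dot\ve/\ve^2$ are smooth functions divided by powers of $\eta$. Their expansions in $\eta$ are those given by $\mathcal X$, so there are no poles.
\end{proof}

On the section $x=0$ we use the coordinates $(J,t,E)$, or the smooth coordinates $(\xi,t,\ve)$ with $\xi=(12J\ve)^{1/3}$. Let $\Phi(\theta,\xi,t,\ve)$ be the image of such a point under the time $\theta$ flow of $J$. Then
$$\Phi^*\lambda=\lambda_0+dO(1/\ve),\qquad \lambda_0=-J\,d\theta-E\,dt .$$
Writing $\sigma=\sigma(x,t,E,J)$, along the flow we have
\begin{equation}\label{Flow}
dt/dx=\sigma_E,\qquad dE/dx=-\sigma_t,\qquad d\theta/dx=-\sigma_J .
\end{equation}
To leading order in $\xi$ these equations read
$$\frac{dt}{dx}=\ve|\gamma_x|,\qquad \frac{d\ve^{-1}}{dx}=-\partial_t|\gamma_x|+O(\ve),\qquad \frac{d\theta}{dx}=\frac{k_\ve^{2/3}|\gamma_x|}{(12J\ve)^{1/3}}.$$
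Hence the point $(\xi,t,\ve)$ of the section reaches the position $x$ with
\begin{equation}\label{Pos}
\begin{aligned}
t(x)&=t+\ve\big(s(x,t)+O(\xi)+O(\ve)\big),\\
\theta(x)&=\xi^{-1}\Lambda(t)\big(x+\ve b(x)+O(\xi)+O(\ve^2)\big).
\end{aligned}
\end{equation}
Indeed, the expansion gives $b_x=s\Lambda'/\Lambda+\frac43\vartheta_t/k-\frac13s_t$. This agrees with \eqref{Defb} because $\partial_t|\gamma_x|=3|\gamma_x|\Lambda'/\Lambda-2\vartheta_{xt}/k$.

Let $\nu=\theta(1)$, the number of collisions per revolution. The \emph{model return map} is
$$R_0(\theta,J,t,E)=(\theta-\nu,\,J,\,t(1),\,E(1)).$$
Put $Y=J\ve$, and let $I(Y,t)=|\Gamma_t|+O(\xi^2)$ be the frozen value of $\int_0^1\ve\sigma\,dx$. By \eqref{Flow}, $\partial_YI=-\nu$ at $\ve=0$, and under $R_0$
\begin{equation}\label{Model}
t'=t+\ve(I+\nu Y)+O(\ve^2),\qquad 1/\ve'=1/\ve-\partial_tI+O(\ve).
\end{equation}
In particular, one step of $R_0$ changes $I/\ve$ by only $O(\ve)$.

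\subsection{The Return Map}
Let $q$ be a large integer and $h=1/q$. We work in the region $\nu=q+O(1)$, $\ve=O(h)$, where $\xi\asymp h$. Until the end of Section \ref{ScCons}, limits are taken as $h\to0$, and both limits and uniform bounds include all derivatives.

Call a map \emph{slow} if it changes $\lambda_0$ by $d(a/\ve)$ and the five functions $\theta'$, $\xi'$, $(t'-t)/\ve$, $(\ve'-\ve)/\ve^2$, $a$ are smooth in $(\theta,\xi,t,\ve)$. We compare slow maps through these functions, adjusting the free constant in $a/\ve$. Near the identity, slow maps are those with a generating function $S(\theta,J',t,E')$ such that $\ve S$ is smooth.

\begin{lemma}\label{LmR}
There is a chart near $x=0$ in which $F$ is the shift $U:\theta\mapsto\theta+1$, and in which one revolution is given by a slow map $R=R_0\circ\cS$ with $\theta\in\TT$. Here $\cS=\mathrm{id}+O(h^\infty)$. If the wall is perturbed away from $x=0$, the return map in the same chart is still slow.
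\end{lemma}

\begin{proof}
By Lemma \ref{LmJ}, in the chart $\Phi$ the map $F$ is slow and equals $U+O(h^\infty)$. Cutting off the generating function of $FU^{-1}$ gives a slow map $\mathcal C=\mathrm{id}+O(h^\infty)$ which is the identity near $\theta=0$ and equals $FU^{-1}$ near $\theta=1$. Then $\tilde\Phi=\Phi\mathcal C$ satisfies $F\tilde\Phi=\tilde\Phi U$ near $\theta=0$, and we extend it by this relation. The map $R=U^{-q}\tilde\Phi^{-1}F^q\tilde\Phi$ commutes with $U$. It equals $R_0+O(h^\infty)$, since only $O(q)$ errors accumulate.

It remains to see that $R$ preserves $\oint\lambda_0$ on the cylinder. For an arc $c$ from $z$ to $Fz$, the number $\int_c\lambda-\mathfrak a(z)$ does not change when $c$ is replaced by $Fc$. In the chart $\tilde\Phi$ it equals $\oint_c\lambda_0$ plus a constant. This argument applies to a perturbed wall as well.
\end{proof}

\subsection{The Rescaled Coordinates}
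Near $t=t_i$ the map $R_0$ has a first integral modulo $O(\ve^\infty)$, of the form $\xi^3$ times a smooth positive function of $(\xi,t,\ve)$, which equals $Y/I$ when $\ve=0$ and when $t=t_i$. Indeed, $Y/I$ solves the leading equation by \eqref{Model}. Each further Taylor coefficient in $\ve$ solves a linear transport equation along a vector field transversal to $t=t_i$.

Write the level $c_i$ of this integral as $J=K(t,E)$. The frozen value of $\nu$ on it is $\nu_0(t)=(\kappa(t)/c_i)^{1/3}$ plus a uniformly smooth function of $t$. Choose $c_1,c_2$ so that $\nu_0(t_1)=q+\frac32$ and $\nu_0(t_2)=q-\frac12$. Then
\begin{equation}\label{ci}
c_i=\kappa(t_i)h^3(1+o(1)).
\end{equation}
Let $\psi=\int_{t_i}^t\partial_KE(K,t)\,dt$, so that $dK\wedge d\psi=dE\wedge dt$. Define $(y,T,e)$ by
$$J=K(1-3hy),\qquad T=C_ih^{11/2}\psi/K,\qquad e=h^2/K .$$
The ratios $\ve K/h^3$, $eh/\ve$ and $T\sqrt h/(t-t_i)$ are uniformly smooth positive functions of $(t,\ve)$. We call $|T|\le3$ the \emph{$i$-th window}. For suitable constants $C_i>0$, in the first and second window respectively,
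\begin{equation}\label{nu0}
\nu_0-q\to\tfrac32-T^2,\qquad \nu_0-q\to-\tfrac12+T^2 .
\end{equation}
We extend $K$ outside the windows by interpolating, on the time scale $\sqrt h$, to the level where the frozen value of $\nu$ is $q$. Then $y$ and $\nu_0$ are defined for all $t$, and a coordinate $T$ can be centered at any time. At $e=0$ we have $\nu=\nu_0+y+o(1)$.

The forms $K\,d\psi$ and $E\,dt$ differ by the differential of $\ve^{-2}$ times a smooth function. So $\cS$ has a generating function $S(\theta,J',\psi,K')$,
\begin{equation}\label{Gen}
J'-J=S_\theta,\quad K'-K=S_\psi,\quad \theta'-\theta=-S_{J'},\quad \psi'-\psi=-S_{K'},
\end{equation}
of the form $S=3h^3G(\theta,y,T,e)/e$ with $G$ smooth. Here $(y,T,e)$ are computed from $(J',\psi,K')$. At $e=0$ we obtain the area preserving \emph{frozen return map} $f_t$:
\begin{equation}\label{Frozen}
\theta'=\theta+G_y(\theta,y')-\nu(y'),\qquad y'=y-G_\theta(\theta,y').
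\end{equation}

\subsection{The Effect of a Perturbation}
Let $a\in(0,1)$ be rational with $aq\in\mathbb Z$. Let $x_a(t)$ be the position where $\theta(x)=aq$ for $y=e=0$. A \emph{patch at $a$} is a function
$$\tfrac14h^3\Lambda(t)^2k(a,t)^{-1/3}\,m(X,T),\qquad X=(x-x_a(t))/h .$$
Here $T$ is the frozen value of that coordinate at time $t$, and the profile $m$ is uniformly smooth and vanishes for $|X|\ge3$. We displace the wall along $\bn$ by
$$\mu=h^N$$
times a finite sum of patches at points $a_j$, with profiles $m=(m_j)$. The number $N$ is large and fixed. Let $G(m)$ be the resulting function $G$, so that $G(0)=O(h^\infty)$. Below, $C$ does not depend on $N$, and \emph{tame} is meant in the sense of \cite{H}.

\begin{lemma}\label{LmVar}
We have $\cS=\mathrm{id}+O(\mu h^{-C})$ in the variables $(\theta,y,T,e)$, and
\begin{equation}\label{Var}
\mu^{-1}DG(m)\dot m=\sum_j\sum_{n\in\mathbb Z}\big[w_j\,\dot m_j(X_j,T_j)\big](\theta+n,y,T,e).
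\end{equation}
The functions $w_j$, $X_j$, $(T_j-T)/e$ differ from their values for the flow of $J$ by $\mu h^{-C}$ times smooth tame functions of $m$, with bounds uniform in $h$. The values for the flow satisfy the following.
\begin{itemize}
\item[(a)] At $e=0$, $w_j\to1$ and $X_j\to\theta-a_jy$, for all times.
\item[(b)] In a window, $w_j\to1$, $X_j\to\theta-a_jy-b_je$ and $(T_j-T)/(\sqrt h\,e)\to s_j$. Here $(b_j)$ and $(s_j)$ are positive multiples of the vectors $(b(a_j))$ and $(s(a_j))$ at $t=t_i$.
\item[(c)] In a window put $y=0$, and take $X_j$, $T$ and $\tilde e=\sqrt h\,e$ as independent variables. Then $w_j\,\partial\theta/\partial X_j\to1$ and $T_j\to T+s_j\tilde e$.
\end{itemize}
\end{lemma}

\begin{proof}
A bounded number of collisions in each revolution meet the patches. Near them use the variables $X,\eta/h,\ell/h,T,\ve/h$. Divide the tangential component of \eqref{Coll} by $h$ and the normal component by $h^2$. The resulting equations are uniformly smooth and uniformly nondegenerate, and $m$ enters with the factor $\mu$. Composition and the solution of such finite-dimensional equations are smooth tame operations. Each of $\theta-aq$, $y$, $T$, $e$ is $h^{-1}$ times a uniformly smooth function of these variables, so returning to them costs a fixed power of $h$. The other collisions act as $U+O(h^\infty)$. This proves the estimate for $\cS$, and the same estimate for the position, time and velocity of every collision.

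Moving the wall inward by $\delta n$ changes the action of a trajectory with fixed ends by $-2\sum\ve^{-1}\sin\eta\;\delta n$, summed over its collisions. Up to sign, $S$ is this action plus terms depending only on the endpoints, and the boundary variations cancel when $(\theta,J',\psi,K')$ is fixed. So $\delta S=2\sum\ve^{-1}\sin\eta\;\delta n$. This is \eqref{Var}, where $(X_j,T_j)$ locates the collision with number $a_jq$. Since $\eta\sim\frac12\xi k^{1/3}$, $K\sim\xi^3/(12\ve)$ and $\xi\sim h\Lambda$, our normalization of a patch gives $w_j\to1$.

For the flow, this collision occurs where $\theta(x)=\theta+a_jq$. We have
$$\xi=\xi|_{y=e=0}\,(1-hy+o(h))$$
when $e=0$. In a window the same holds for all $e$, because $\ve K$ does not depend on $\ve$ at $t=t_i$. Also $x_{a_j}'(t)=O(\sqrt h)$. Now (a) and (b) follow from \eqref{Pos}. For (c), note that by \eqref{Pos} the collision time and $w_j\,\partial\theta/\partial X_j$ are uniformly smooth in $X_j$ and the \emph{unscaled} variables $t,\ve$. Both $t-t_i$ and $\ve$ are $\sqrt h$ times uniformly smooth functions of $(T,\tilde e)$.
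\end{proof}

\section{Construction of the Accelerator}\label{ScCons}

\subsection{An Almost Invariant Hypersurface}
Identify $\TT$ with the projective line through the angle $\pi\theta$. Rotations are then M\"obius maps, and so is the time $r$ map $M_r$ of the vector field $\cos(2\pi\theta)\partial_\theta$. Fix a smooth function $\chi(T)\ge0$ which vanishes on $[-1,0.5]$ and equals $1$ outside $[-1.1,0.6]$. Fix a smooth $\varphi$ supported in $[-1,1]$ with $\sum_n\varphi(X+n)=1$.

Consider one window. By Lemma \ref{LmGen} there are $22$ rational points $a_j$ at which the vectors
\begin{equation}\label{Vand}
(a_j),\qquad (b_j^ms_j^p)\quad(m+p\le5)
\end{equation}
are linearly independent. Choose $d_j$ with $-2\pi\sum d_ja_j=1$ and $\sum d_jb_j^ms_j^p=0$ for $m+p\le5$. Put
$$m_j^0=d_j\,\chi(T)\,\varphi(X)\sin2\pi X .$$
We let $q\to\infty$ through even multiples of all the denominators of the $a_j$.

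\begin{prop}\label{PrNM}
For large $q$ there are profiles $m_j\to m_j^0$ such that, in the window,
\begin{equation}\label{Goal}
G(\theta,0,T,e)=O(e^6),\qquad G_y(\theta,0,T,0)=M_{\mu\chi(T)}(\theta)-\theta+c(T)
\end{equation}
for some function $c=O(\mu)$.
\end{prop}

\begin{proof}
The unknowns are smooth functions on $[-3,3]^2$, multiplied by a fixed cutoff which equals $1$ for $|X|\le2$. Let $\langle\cdot\rangle$ be the mean in $\theta$ and $\Pi=1-\langle\cdot\rangle$. Let $G_l$ be the coefficient of $e^l$ in $G$ at $y=0$. We have to solve $\mathcal P(m)=0$, where $\mathcal P$ has the components
$$\mu^{-1}\Pi G_l,\qquad \mu^{-1}h^{-l/2}\langle G_l\rangle\qquad(0\le l\le5),$$
$$\mu^{-1}\Pi\big(G_y|_{y=e=0}-M_{\mu\chi}(\theta)+\theta\big).$$
By Lemma \ref{LmVar}, $\mathcal P$ is smooth and tame near $m^0$, uniformly in $h$. For the means this uses part (c) and the fact that $N$ is large. By part (b),
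\begin{equation}\label{Lim}
\mu^{-1}G(m^0)\to\chi(T)\sum_jd_j\sin2\pi(\theta-a_jy-b_je).
\end{equation}
By part (c) and $\int m_j^0\,dX=0$, the weighted means tend to zero. Hence $\mathcal P(m^0)\to0$.

We now construct a right inverse of $D\mathcal P(m)$. Denote the prescribed components by $r_l,\bar r_l,r_y$. We look for $\dot m_j$ such that
$$\dot m_j(X_j(\theta,0,T,0),T)=\varphi(\theta)u_j(\theta,T),$$
with $u_j$ periodic in $\theta$. Then
$$\dot m_j(X_j,T_j)=(\varphi u_j)(\theta+\alpha_j,\,T+\sqrt h\,\beta_j),$$
where $\alpha_j$ vanishes at $y=e=0$, $\beta_j$ vanishes at $e=0$, and $\alpha_j\to-a_jy-b_je$, $\beta_j\to s_je$. Expand by Taylor's formula, move all derivatives to the left by Leibniz's rule, and sum over $n$. As a series in $(y,e)$, the right side of \eqref{Var} becomes
$$\sum_{m,p\ge0}\partial_\theta^m(\sqrt h\,\partial_T)^p\sum_jA_{jmp}u_j .$$
Here $A_{jmp}$ is periodic in $\theta$, lies in the ideal $e^p(y,e)^m$, and tends to
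$$(-a_jy-b_je)^m(s_je)^p/(m!\,p!).$$
Write $A^{(l)}$ and $A^{(y)}$ for the coefficients of $e^l$ and of $y$. For the oscillating parts we require the coefficient of each positive power of $\partial_T$ to vanish separately. Inverting $\partial_\theta$ on functions of zero mean, we impose
\begin{align}
\sum_{m\le l-p}\partial_\theta^{\,m-l+p}\,\Pi\sum_jA^{(l)}_{jmp}u_j&=\delta_{p0}\,\partial_\theta^{-l}r_l\qquad(0\le p\le l\le5),\label{Sys1}\\
\sum_{m\le1}\partial_\theta^{\,m-1}\,\Pi\sum_jA^{(y)}_{jm0}u_j&=\partial_\theta^{-1}r_y .\label{Sys2}
\end{align}
For the means we first unfold the sum over $n$ into an integral over the line, and take $\theta+\alpha_j$ as the variable of integration. By Lemma \ref{LmVar}(c), the coefficient of $\tilde e^{\,l}$ is then $\sum_{p\le l}\partial_T^p\langle\sum_jB_{jlp}u_j\rangle$, with $B_{jlp}\to\delta_{lp}s_j^l/l!$. With $\partial_T^{-1}=\int_0^T$ we impose
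\begin{equation}\label{Sys3}
\sum_{p\le l}\partial_T^{\,p-l}\Big\langle\sum_jB_{jlp}u_j\Big\rangle=\partial_T^{-l}\bar r_l\qquad(0\le l\le5).
\end{equation}

No derivative of $u$ appears in \eqref{Sys1}--\eqref{Sys3}. Up to nonzero factors, the left sides tend to
$$\Pi\sum_jb_j^{l-p}s_j^pu_j,\qquad \Pi\sum_ja_ju_j,\qquad \sum_js_j^l\langle u_j\rangle .$$
By \eqref{Vand} this limit operator has a right inverse with constant coefficients. The difference from the limit is built from $\Pi$, $\langle\cdot\rangle$, $\partial_\theta^{-1}$, $\partial_T^{-1}$ and multiplications by small functions. So a Neumann series solves the system in $C^0$. Differentiating the equations and interpolating gives tame $C^r$ estimates by induction on $r$. We obtain a smooth tame family of right inverses, uniformly for large $q$.

We use the Nash--Moser theorem in the following form \cite[Part III, Theorem 1.1.3]{H}. A smooth tame map between tame Fr\'echet spaces, whose derivative has a smooth tame family of right inverses, has a smooth tame local right inverse through every point. Apply it to $\mathcal P$ acting on sequences indexed by $q$, with the norms $\sup_q\|\cdot\|_{C^r}$. These sequence spaces are again tame. If the terms with $q\ge q_0$ of $\mathcal P(m^0)$ are replaced by zero, the resulting sequence tends to $\mathcal P(m^0)$ as $q_0\to\infty$. Its preimage tends to $m^0$ and provides the solutions.
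\end{proof}

\subsection{The Cycle}
With $z=(\theta,y)$, write the return map as
\begin{equation}\label{Ret}
\begin{gathered}
z'=f_t(z)+O(\ve),\qquad t'=t+\ve L(z,t)+O(\ve^2),\\
1/\ve'=1/\ve+B(z,t)+O(\ve),
\end{gathered}
\end{equation}
where $L>0$.

\begin{prop}\label{PrCycle}
For large $N$ and then large $q$, the patches can be chosen as follows. Four \emph{junction} times divide the time circle into two \emph{free} and two \emph{locked} open intervals, which alternate. The time $t=0$ lies in a locked interval, and the following hold.
\begin{itemize}
\item[(P1)] Near the closure of a free interval, $y'=O(\ve^6)$ on $y=0$. The restriction $g_t$ of $f_t$ to $y=0$ is a M\"obius map, and $\partial\theta'/\partial y\ne0$. In the free interval $g_t$ has a positive invariant probability density $\rho_t(\theta)$, smooth in $(t,\theta)$. Its rotation number $\omega(t)$ has exactly one critical point there, which is nondegenerate. At a junction $g_t$ is parabolic and its trace has nonzero derivative.
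\item[(P2)] On the closure of a locked interval, $f_t$ has a fixed point $z_*(t)$ which is smooth in $t$. In the interior it is elliptic, with rotation angle in $(0,\pi/2)$. At a junction it is the parabolic point of $g_t$. It lies on the same side of $y=0$ just before and just after each free interval.
\item[(P3)] Let $\langle\cdot\rangle_t$ be the average over $y=0$ with density $\rho_t$ in the free intervals, and the value at $z_*(t)$ in the locked intervals. Then
$$\zeta:=\int_0^1\frac{\langle B\rangle_t}{\langle L\rangle_t}\,dt>0 .$$
\end{itemize}
The displacement of the wall has $C^r$ norm $O(h^{N+3-r})$.
\end{prop}

\begin{proof}
In both windows start with the patches of Proposition \ref{PrNM}.

(P1) If $J'=K'$, then \eqref{Gen} and \eqref{Goal} give $J-K=O(e^5)$, that is, $y=O(e^6)$. So $\cS$ preserves $y=0$ up to $O(\ve^6)$, and so does $R_0$. By \eqref{Frozen}, $g_t=M_{\mu\chi}-\tilde\nu$ with $\tilde\nu=\nu_0-c$. Its trace is $\pm2\cos(\pi\tilde\nu)\cosh(\pi\mu\chi)$.

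By \eqref{nu0}, $\tilde\nu$ crosses an integer transversally near each of $T=-\sqrt{3/2}$ and $T=\pm\sqrt{1/2}$. Near $-\sqrt{1/2}$ and near the critical point of $\tilde\nu$, the map $g_t$ is a rotation. Near each of the other two crossings it is hyperbolic on a short interval. We take the free interval to be the gap between these two short intervals. The trace formula gives the claims about $g_t$ and $\omega$. Finally, $\partial\theta'/\partial y\to-1$.

(P2) Put $\hat q=q+1$ on the locked interval following the first free interval, and $\hat q=q$ on the other one. At the junctions $\nu_0=\hat q+O(\mu)$. By \eqref{Frozen}, the critical points of
$$W=G-\int(\nu-\hat q)\,dy$$
are fixed points of $f_t$, with trace $2-\det D^2W/(1+G_{\theta y})$.

Near a junction $G=y\hat G$, and by \eqref{Lim} we have $\hat G/\mu\to\cos2\pi\theta+O(y)$. In the first window $\nu_0>\hat q$ on the free side of both junctions, so the parabolic point is the maximum of $\hat G(\cdot,0)$. Apply the implicit function theorem to $\mu^{-1}\hat G_\theta=0$, $W_y=0$. It gives a smooth branch $z_*=(\theta_*,y_*)$ through this point, on a $T$-interval independent of $h$, with $y_*=\hat q-\nu_0+o(1)$ in $C^1$. On the locked side $y_*>0$, and
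$$\det D^2W=-y_*\hat G_{\theta\theta}\,(1+o(1))$$
is positive and small. In the second window the parabolic point is the minimum of $\hat G(\cdot,0)$, and $y_*<0$ on both locked sides. The determinant is again positive and small.

We continue the branch as follows. On a short fixed $T$-interval, at a small fixed distance from the junction, interpolate linearly between the window patches and a single patch at $a=\frac12$. Keep only this patch on the rest of the locked interval. Its profile is $\varphi(X)\cos2\pi(X-X_0(t))$. By Lemma \ref{LmVar}(a), we can choose $X_0$ so that its limiting contribution to $G/\mu$ on the level $\nu=\hat q$ is $\cos2\pi(\theta-\theta_0(t))$, with $\theta_0=0$ in the first window and $\theta_0=\frac12$ in the second. Throughout this continuation, the limit of $G/\mu$ on that level is a first harmonic with amplitude bounded below. Near its maximum $W$ has a unique critical point, which is smooth in $t$ and has $\det D^2W\asymp\mu$. This proves (P2).

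(P3) The functions $L$ and $B$ are within $O(\mu h^{-C})$ of their values in \eqref{Model}. In the free intervals $Y=c_iI$, and in the locked intervals $\nu=\hat q+O(\mu)$. So, up to $O(\mu h^{-C})$, $\zeta$ is the increment of $\log V$ over one period under
$$\dot V/V=-\partial_tI/(I+\nu Y),$$
along the closed path formed by the curves $Y=c_iI$ and $\nu=\hat q$. Since $\partial_YI=-\nu$, the product $VI$ is constant on the former and $V(I+\hat qY)$ is constant on the latter. By \eqref{ci},
\begin{align*}
\zeta&=\log\frac{1+(q+1)c_1}{1+qc_1}-\log\frac{1+(q+1)c_2}{1+qc_2}+O(\mu h^{-C})\\
&=\big(\kappa(t_1)-\kappa(t_2)+o(1)\big)h^3>0 .\qedhere
\end{align*}
\end{proof}

\section{Adiabatic Estimates}\label{ScAd}
We now fix the table of Proposition \ref{PrCycle}. Constants may depend on it, and limits are taken at high speed. By \eqref{Ret}, $\ve$ changes by a bounded factor in bounded time. So let $\ve\asymp\ve_0$ with $\ve_0\to0$, and put
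$$\delta=10^{-4},\qquad A_0=\ve_0^{1-\delta}.$$
Let $\tau$ be the signed distance from $t$ to the nearest junction, negative on the free side. The collision angle will not appear again, and we set
$$\varpi=\max(|\tau|^{1/2},A_0^{1/3}),\qquad \eta=\ve/\varpi^3 .$$
We treat separately the free zone $\tau\le-\ve_0^{0.66}$, the locked zone $\tau\ge\ve_0^{0.66}$, and the transition zone between them. In the first two $\eta\lesssim\ve^{0.01}$. In the third $\ve^{0.01}\lesssim\eta\lesssim\ve^{\delta}$. In each zone we define an action $A(z,t)$, which is an area in the $(\theta,y)$-plane.

The \emph{exceptional set} $\mathcal Z$ consists of the points with $|y|\le\ve^4$ whose time lies in the neighborhoods given by (P1). In this section all orbits avoid $\mathcal Z$. In those neighborhoods we then have
\begin{equation}\label{Near}
\begin{aligned}
\theta'&=g_t(\theta)+yp_1+\ve p_2+O(y^2+\ve^2),\\
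y'&=\frac{y}{g_t'(\theta)}\big(1+yp_3+\ve p_4+O(y^2+\ve^2)\big),
\end{aligned}
\end{equation}
with smooth $p_i(\theta,t)$. In particular $y$ keeps its sign. We assume that the side in (P2) is $y>0$, the other case being symmetric.

Near a junction we put the parabolic point at $\theta=0$. Giving $\theta$ weight one and $y,\tau$ weight two, $f_t$ has the leading terms
\begin{equation}\label{Loc}
\theta'=\theta+k_1\theta^2+k_2\tau+k_3y+\dots,\qquad y'=y(1-2k_1\theta+\dots).
\end{equation}
By (P1), $k_1k_2<0$. By (P2), $z_*=O(\tau)$ and $y_*\sim-k_2\tau/k_3>0$ for $\tau>0$, so $k_1k_3>0$.

\subsection{The Free Zone}
Here $A=y/\rho_t(\theta)$.

\begin{lemma}\label{LmFree}
There is an integrable function $\varrho(t)$, independent of $\ve_0$, with the following property. Along any orbit segment in the free zone with $0<A\lesssim A_0$, the increments of $\log A$ and $\log\ve^{-1}$ are
$$\int\varrho\,dt+o(1)\qquad\text{and}\qquad\int\frac{\langle B\rangle_t}{\langle L\rangle_t}\,dt+o(1).$$
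\end{lemma}

\begin{proof}
Near a junction, $g_t$ is the time-one map of a vector field which is a trigonometric polynomial of degree one, smooth in $t$, and of size $\asymp\theta^2+\varpi^2$. The density $\rho_t$ is its normalized reciprocal. Hence
$$\rho_t\asymp\frac{\varpi}{\theta^2+\varpi^2},\qquad \operatorname{dist}(\omega,\mathbb Z)\asymp\varpi,\qquad |\omega'|\asymp\varpi^{-1}.$$
Each $\theta$-derivative of $\log\rho_t$ costs at most $\varpi^{-1}$, and each $t$-derivative at most $\varpi^{-2}$. These derivatives are rational trigonometric functions of bounded degree, so their variations in $\theta$ obey the same bounds. By \eqref{Near}, one step changes $\log A$ by
$$AF_1+\ve F_2+O(A_0^2\varpi^{-4}),$$
where
\begin{align*}
F_1&=\rho_t\,\big(p_3-p_1(\partial_\theta\log\rho_t)\circ g_t\big),\\
F_2&=p_4-p_2(\partial_\theta\log\rho_t)\circ g_t-L\,(\partial_t\log\rho_t)\circ g_t .
\end{align*}
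Both functions have size and variation $O(\varpi^{-2})$. The angle $\phi=\int_0^\theta\rho_t$ advances by $\omega(t)+O(A_0\varpi^{-2})$.

The frozen map preserves $d\phi\wedge dA$. To first order in $A$ this says that $2F_1$ is a $\phi$-derivative, so $\langle F_1\rangle_t=0$. Both $\partial_\theta\log\rho_t$ and $\partial_t\log\rho_t$ have zero average. Replacing $p_2$ and $L$ by their values at $\theta=0$, we get
$$|\langle F_2\rangle_t|\lesssim1+\varpi^{-2}\langle|\theta|\rangle_t\lesssim\varpi^{-1}\log(2/\varpi).$$
Thus $\varrho=\langle F_2\rangle_t/\langle L\rangle_t$ is integrable.

Call $t$ \emph{good} if $\varpi\le\ve_0^{2\delta}$, or if $\operatorname{dist}(m\omega(t),\mathbb Z)\ge\ve_0^{14\delta}$ for $1\le m\le\ve_0^{-2\delta}$. At a good time take a block of $n=\lfloor\ve_0^{-17\delta}/\varpi\rfloor$ steps. The points $j\omega$, $0\le j<n$, have discrepancy $O(\ve^{2\delta})$. In the first case this follows from the bound $O(\varpi+1/(n\varpi))$. In the second it follows from the Erd\H os--Tur\'an inequality \cite{KN}, which bounds the discrepancy by a constant times
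$$\frac1{m_0}+\sum_{m\le m_0}\frac{1}{mn\operatorname{dist}(m\omega,\mathbb Z)}$$
for every $m_0$. Within the block, $\phi$ deviates from the rigid rotation by
$$O(nA_0\varpi^{-2}+n^2\ve\varpi^{-1})=O(\ve^{-34\delta}\eta)=o(\ve^{2\delta}).$$
The relative changes of $A,\ve,\varpi$ obey the same bound. By Koksma's inequality \cite{KN}, a block average differs from the integral by at most the variation times the discrepancy. So we may replace $F_1,F_2,L,B$ by their averages. The total error in $\log A$ is $O(\ve^{2\delta}A_0\ve^{-1}\int\varpi^{-2}dt)=o(1)$, and the error in $\log\ve^{-1}$ is smaller. A last incomplete block contributes $o(1)$.

At a bad time take a single step. Since the critical point of $\omega$ is nondegenerate, the bad times form $O(\ve^{-4\delta})$ intervals of total length $O(\ve^{6\delta})$. So there are $O(\ve^{6\delta-1})$ such steps, and each contributes $O(\ve^{1-5\delta})$.
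\end{proof}

\subsection{The Locked Zone}
Here $A$ is the area of the ellipse through $z$ which is centered at $z_*(t)$ and invariant under $Df_t(z_*)$.

\begin{lemma}\label{LmLock}
There is a bounded function $\varrho(t)$, independent of $\ve_0$, such that along any orbit segment in the locked zone with $A\asymp A_0$, the increment of $\log A$ is $\int\varrho\,dt+o(1)$.
\end{lemma}

\begin{proof}
Split the zone into $O(|\log\ve|)$ intervals on which $\tau$ changes by at most a factor of two, and fix the value of $\varpi$ on each. Use the variables $(\theta-\theta_*)/\varpi$, $(y-y_*)/\varpi^2$, $\tau/\varpi^2$ and $\eta$. By \eqref{Ret} and \eqref{Loc}, the first two change in one step by $\varpi$ times a uniformly smooth function. The third changes by $O(\varpi\eta)$, and the fourth by $O(\varpi\eta^2)$.

The rotation angle $\beta$ at $z_*$ satisfies $|e^{im\beta}-1|\gtrsim\varpi$ for $1\le m\le4$. The nonlinear terms also carry the factor $\varpi$. So the Birkhoff normalization of the frozen map through degree three is a uniformly smooth area preserving change of variables. In the resulting complex coordinate $Z$, the full map is
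\begin{align*}
Z'={}&e^{i\beta}Z(1+i\varpi c|Z|^2)+\varpi\eta\,(l_0+l_1Z+l_2\bar Z)\\
&+\varpi\,O(|Z|^4+\eta|Z|^2+\eta^2),
\end{align*}
with $c$ real. The substitution $Z\mapsto Z+\eta(\tilde l_0+\tilde l_2\bar Z)$, with uniformly smooth coefficients, removes $l_0$ and $l_2$ and keeps the form of the remainder. We have $|Z|\asymp r$, where
$$r^2=A_0/\varpi^3\asymp\ve^{-\delta}\eta,\qquad r\lesssim\ve^{0.0049}.$$
Therefore
$$|Z'|^2=\big(1+2\varpi\eta\operatorname{Re}(e^{-i\beta}l_1)\big)|Z|^2+\varpi\,O(r^5+\eta r^3+\eta^2r).$$

The term $2\varpi\eta\operatorname{Re}(e^{-i\beta}l_1)$ is the part linear in $\ve$ of the Jacobian of $Z\mapsto Z'$ at $Z=0$, before the last substitution and with $(t,\ve)$ fixed. The normalization fixes the origin for every $t$ and has constant Jacobian. So this term can be computed from the map $z-z_*(t)\mapsto z'-z_*(t')$. It equals $\ve j(t)$, with $j$ smooth up to the junctions. Put $\varrho=j/\langle L\rangle_t$.

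Each interval contains $O(1/(\varpi\eta))$ steps, and $A=\pi\varpi^3|Z|^2(1+O(r))$. So it contributes to $\log A$ an error $O(r^3/\eta+r+\eta/r)=O(\ve^{0.004})$.
\end{proof}

\subsection{The Transition Zone}
Put $(u,w)=\sqrt y\,(\cos\pi\theta,\sin\pi\theta)$, defined up to sign. Since $g_t$ is M\"obius, the map $(\theta,y)\mapsto(g_t(\theta),y/g_t'(\theta))$ is linear in $(u,w)$. By \eqref{Near}, the return map differs from it by a turn through the angle $\pi yp_1+O(y^2+\ve)$ and a dilation by $1+O(y+\ve)$. Together with \eqref{Loc}, this gives the leading terms
$$u'=u-(k_1/\pi)w,\qquad w'=w+\pi(k_2\tau u+k_3u^3).$$
Rescale $u,w,\tau$ by constants, and let $D=|u|/\varpi+|w|/\varpi^2$. For bounded $D$ and all $\theta$, using $|\theta|y\lesssim|w|\sqrt y$, we obtain
\begin{equation}\label{Duff}
u'=u+w+O(\varpi^3D),\qquad w'=w+\tau u-u^3+O(\varpi^4D).
\end{equation}
The increment $\Delta\tau$ has constant sign and size $\asymp\ve$. It is constant up to a relative error $O(|\theta|+\ve^{0.6})$. For
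$$H=\tfrac12w^2-\tfrac12\tau u^2+\tfrac14u^4$$
one step gives
\begin{equation}\label{DH}
\Delta H=-\tfrac12u^2\Delta\tau+O(\varpi^6).
\end{equation}

Let $A=A(H,\tau)$ be the $(\theta,y)$-area of the sublevel set of $H$ through the given point. The condition $A\lesssim A_0$ implies that $D$ is bounded. At the two ends of the zone, this action agrees with the previous ones up to $o(A_0)$. Indeed, in the variables $(u/\varpi,w/\varpi^2)$ the centers and the shapes of the invariant ellipses agree up to $O(\varpi)$, while the radius $r=(A_0/\varpi^3)^{1/2}$ satisfies $\varpi\ll r\ll1$ there.

\begin{lemma}\label{LmTrans}
Along any orbit segment in the transition zone with $A\asymp A_0$, the increment of $A$ is $o(A_0)$.
\end{lemma}

\begin{proof}
We write $O^*$ for bounds up to powers of $|\log\ve|$. The \emph{layer} is the set where $\tau>0$ and $|H|\le\varpi^4|\log\ve_0|^{-2}$.

\emph{Outside the layer.} Rescale $u,w,\tau,H,A$ by $\varpi,\varpi^2,\varpi^2,\varpi^4,\varpi^3$, and let each step take time $\varpi$. Since $A\asymp A_0$, the rescaled pair $(H,\tau)$ stays away from $(0,0)$. The flow of $H$ at fixed $\tau$ has period $O(\log|\log\ve|)$, and $A$ has first and second derivatives $O^*(1)$. Take a block of steps lasting one period. By \eqref{Duff} and Gronwall's inequality, it stays within $O^*(\eta+\varpi)=O^*(\eta)$ of the periodic orbit of the flow. This is much less than the size $r$ of that orbit.

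In the strip $|u|\le\ve^{0.1}$ the value of $H$ forces $|w|\gtrsim\ve^{0.01}$. So the block crosses this strip a bounded number of times, and spends a fraction $O(\ve^{0.09})$ of its steps there. At all other steps $|\theta|\lesssim\varpi\ve^{-0.1}$. Hence $\Delta\tau$ is constant over the block up to a mean relative error $O(\eta)$.

The ratio $\partial_\tau A/\partial_HA$ is the average of $u^2/2$ over the periodic orbit. So by \eqref{DH} the first order changes of $A$ cancel. In the original units, the block changes $A$ by $O^*(\eta^2\varpi^3)$, while $\tau$ changes by at least a constant times $\eta\varpi^2$. All the blocks together contribute
$$O^*\Big(\int\eta\varpi\,d\tau\Big)=O^*(\ve)=o(A_0).$$
An incomplete block also contributes $O^*(\ve)$.

\emph{Between the first and the last visit to the layer.} Here $\varpi\asymp A_0^{1/3}$ and $\tau\asymp\varpi^2$. By \eqref{DH}, $H$ is monotone up to a total error $O(\varpi^8/\ve)$. So $|H|\lesssim\varpi^4|\log\ve|^{-2}$ throughout.

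The origin is a saddle of \eqref{Duff}, and the errors are proportional to $D$. Suppose that $D$ is less than a small constant. If the unstable coordinate dominates, it continues to dominate and grows by a factor $1+c\varpi$ at each step. Otherwise the stable coordinate dominates and decays at such a rate. Since $y\ge\ve^4$, the orbit leaves this neighborhood within $O(|\log\ve|/\varpi)$ steps. Outside it, the smallness of $H$ forces $|u|\gtrsim\varpi$, and this persists for $\gtrsim1/\varpi$ steps.

By \eqref{DH}, every stretch of $C|\log\ve|/\varpi$ steps therefore moves $H$ by $\gtrsim\ve\varpi$, always in the same direction. So the whole crossing changes $\tau$ by $O(\varpi^2/|\log\ve|)$. The rescaled function $A$ is continuous, so $A$ changes by $o(A_0)$.
\end{proof}

\subsection{One Period}
Put $M=\exp\int_0^1\varrho\,dt$. Let $(A,\ve)$ and $(\bar A,\bar\ve)$ be the values at the first returns after the times $0$ and $1$.

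\begin{prop}\label{PrPer}
Consider an orbit with $\ve\asymp\ve_0$ which avoids $\mathcal Z$. If $A\le A_0$, then it continues forward to time $1$, and $\bar A\le(M+o(1))A_0$. If $\bar A\le MA_0$, then it continues backward to time $0$, and $A\le(1+o(1))A_0$. In both cases $\bar\ve=(e^{-\zeta}+o(1))\ve$. The estimates are uniform.
\end{prop}

\begin{proof}
Follow $\tilde A=A\exp(-\int_0^t\varrho)$ in the chosen direction of time. While $\tilde A\le2A_0$, the one-step formulas above show that a single step changes it by $o(A_0)$, and so does a change of zone. By Lemmas \ref{LmFree}--\ref{LmTrans}, it changes by $o(A_0)$ on any segment where $A_0/2\le\tilde A\le2A_0$. Hence it never exceeds $(1+o(1))A_0$. By (P2), the orbit reaches the second end of each free interval on the side where Lemma \ref{LmTrans} applies.

The formula for $\bar\ve$ follows from Lemma \ref{LmFree} in the free zones, and from \eqref{Ret} with $z=z_*+o(1)$ in the locked zones. The transition zones last for a time $o(1)$.
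\end{proof}

\section{The Trapping Region}\label{ScTrap}

\begin{proof}[Proof of Theorem \ref{thm1}]
The tables of Proposition \ref{PrCycle} are dense in $\mathcal K$, by Lemma \ref{LmGen} and because $N$ and $q$ can be taken arbitrarily large. Fix one of them.

Lebesgue measure on initial conditions is the symplectic volume on the space of trajectories. On the section it equals $d\theta\,dJ\,dt\,dE$, which is $\ve^{-4}\,d\theta\,dy\,dt\,d\ve$ times a smooth positive function. This has two consequences.
\begin{itemize}
\item[(i)] The trajectories which meet $\mathcal Z$ with $\ve\lesssim\ve_0$ during a given period have measure $O(\ve_0)$.
\item[(ii)] The first returns after time $0$ fill a slab of width $\sim\ve L$ in $t$. So the trajectories with $V\le1/\ve\le2V$ and $A\le a$ at that return have measure $(C_*+o(1))aV^2$ as $V\to\infty$ and $a\to0$, where $C_*>0$.
\end{itemize}

We first bound $M$. Let $V=1/\ve_0$, and take the trajectories with $\bar A\le MA_0$ and $e^\zeta V\le1/\bar\ve\le2e^\zeta V$. Apply the backward part of Proposition \ref{PrPer}. Apart from a set of measure $O(\ve_0)$, these trajectories have $A\le(1+o(1))A_0$ and $(1-o(1))V\le1/\ve\le(2+o(1))V$. Comparing the two measures by (ii), we get
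$$M\le e^{-2\zeta}<e^{-(1-\delta)\zeta}.$$

Fix a small $\ve_*$. Let $\mathcal T_n$ be the set of trajectories whose first return after time $n$ satisfies
$$A\le\ve^{1-\delta},\qquad \ve\le\ve_* .$$
Take a trajectory in $\mathcal T_n$ which avoids $\mathcal Z$ during the next period, and apply Proposition \ref{PrPer} with $\ve_0=\ve$. By the bound on $M$ and by (P3), it belongs to $\mathcal T_{n+1}$ and has $\bar\ve\le e^{-\zeta/2}\ve$. So by (i), the trajectories of $\mathcal T_0$ which first meet $\mathcal Z$ in the $n$-th period have measure $O(\ve_*e^{-n\zeta/2})$. The sum over $n$ is finite.

On the other hand, by (ii) the part of $\mathcal T_0$ with $V\le1/\ve\le2V$ has measure $\asymp V^{1+\delta}$. Hence a set of infinite measure belongs to every $\mathcal T_n$ and never meets $\mathcal Z$. These trajectories are regular, and along them $\ve/\bar\ve\to e^\zeta$. Within each period $|v|\asymp1/\ve$, and the theorem follows.
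\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
A trajectory which starts inside the table, is regular up to time $n$ and does not collide at time $n$ depends continuously on the table. By Fatou's lemma, $\Gamma\mapsto\mathcal E_\Gamma(n)$ is lower semicontinuous. So the sets
$$\mathcal U_m=\{\Gamma:\ \mathcal E_\Gamma(n)>e^{\phi(n)}\text{ for some }n\ge m\}$$
are open. For a table given by Theorem \ref{thm1}, there is a set of positive probability on which $|v(n)|^2\ge ce^{\zeta n}$ for all $n$, with $c>0$. Collisions at integer times occur only on a null set. So this table lies in every $\mathcal U_m$, and $\bigcap_m\mathcal U_m$ is a dense $G_\delta$ set.
\end{proof}

\section{Conclusion}\label{ScEnd}
Exponential acceleration on a set of infinite measure requires neither singularities nor a special shape or motion of the wall. It occurs arbitrarily close to every smooth strictly convex periodically moving table. In particular, no subexponential bound on the mean energy can hold on an open set of such tables.

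The conjectures of \cite{GRT14,B} predict more, namely exponential acceleration of most fast particles in a typical table. We have not proved this. Our accelerating set has zero density at high energy, and the condition \eqref{Goal} is not open. It would be interesting to know whether a positive proportion of fast particles can be accelerated in a dense set of tables, and whether Theorem \ref{thm1} holds for real-analytic walls.

\end{document}
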